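\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\bfG}{\mathbf G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fo}{\mathfrak o}
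\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[The local character expansion in arbitrary characteristic]{The local character expansion for reductive groups over local fields of arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local character expansion for every irreducible representation of every connected reductive group over a non-Archimedean local field, with no condition on the characteristic. When a test measure is contracted to the identity by a small scalar $t^2$, the value of the character on it is a polynomial in $|t|^{-2}$. The coefficients are Fourier transforms of invariant homogeneous distributions on the nilpotent cone, which may have infinitely many orbits. The range of validity is linear in the depth, with a constant that depends only on the rank. It follows that the dimension of the space of vectors fixed by the $n$-th congruence subgroup is eventually a polynomial in $q^n$ on each parity class of $n$. In particular, the Gelfand--Kirillov dimension always exists and is an integer.
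\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper extends the local character expansion of Howe and Harish-Chandra, in an effective form, to all connected reductive groups over all non-Archimedean local fields.

\subsection{Classical results in characteristic zero}
Let $\pi$ be an irreducible representation of a reductive group over a $p$-adic field with residue field of size $q$. The following facts go back to \cite{Howe,HC99}.
\begin{enumerate}
\item Near the identity, and in exponential coordinates, the character of $\pi$ is a linear combination of Fourier transforms of nilpotent orbital integrals.
\item Hence the dimension of the space of vectors fixed by the $n$-th congruence subgroup is, for large $n$ of a given parity, a polynomial in $q^n$.
\item The germs of all characters at the identity span a finite-dimensional space.
\end{enumerate}
The ingredients of these results are missing in positive characteristic. There is no exponential map, there may be infinitely many nilpotent orbits, and Howe's finiteness theorem for the Lie algebra can fail \cite{Wit}. For example, for $\mathrm{SL}_2$ over a local field $F$ of characteristic $2$, the non-zero nilpotent coadjoint orbits are indexed by the infinite group $F^\times/F^{\times2}$, and the Lie algebra has no regular semisimple elements.

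\subsection{Results in arbitrary characteristic}
A test measure on the Lie algebra, once it is contracted far enough towards $0$, can be moved to the group by any chart tangent to the identity, and the outcome is the same for all charts. This allows a formulation with no exponential map. Informally, we prove the following for all groups and all fields.
\begin{enumerate}
\item The value of the character on a contracted test measure has a finite and exact expansion in powers of the contraction parameter. Its coefficients come from invariant distributions on the nilpotent cone (Theorem \ref{thm:exp}).
\item Dimensions of spaces of fixed vectors are polynomial, as in characteristic zero (Theorem \ref{thm:growth}).
\item The expansion holds pointwise in regular directions (Theorem \ref{thm:pt}).
\item The expansions of representations of bounded depth span a finite-dimensional space (Theorem \ref{thm:fin}).
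\end{enumerate}

\subsection{Notation}\label{ssec:intro.not}
Let $F$ be a non-Archimedean local field with ring of integers $\cO$, uniformizer $\varpi$ and residue field of size $q$. We normalize $\val(\varpi)=1$ and $|\varpi|=q^{-1}$, and fix a non-trivial additive character $\psi$. Let $\bfG$ be a connected reductive group over $F$, with group of points $G$ and Lie algebra $\fg$. A constant is called \emph{uniform} if it depends only on the absolute rank of $\bfG$. We denote:
\begin{itemize}
\item by $\chi_\pi$ the character of a representation $\pi$;
\item by $\nu$ the dimension of the unipotent radical of a minimal parabolic $F$-subgroup;
\item by $\cN\subset\fg^*$ the \emph{nilpotent cone}, that is, the set of functionals that vanish on the Lie algebra of some minimal parabolic $F$-subgroup;
\item by $\cG$ the parahoric group scheme of a fixed special vertex $x$ of the building, and $K:=\cG(\cO)$, $K_n:=\ker(\cG(\cO)\to\cG(\cO/\varpi^n))$, $L:=\Lie\cG\subset\fg$;
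\item by $\cH(\fg)$ the space of locally constant compactly supported measures on $\fg$.
\end{itemize}
For $\varphi\in\cH(\fg)$ put $\widehat\varphi(\xi):=\int\psi(\xi(X))\,\varphi(X)$. This identifies $\cH(\fg)$ with $C_c^\infty(\fg^*)$. We say that $\varphi$ has \emph{level} $m\geq1$ if it is supported in $\varpi^{-m}L$ and invariant under $\varpi^mL$. Let $t_*\varphi$ be the push-forward of $\varphi$ under multiplication by $t\in F^\times$.

Since $\cG$ is smooth, for $1\le i\le j\le 2i$ there is a canonical $K$-equivariant isomorphism
\begin{equation}\label{eq:log}
\log:K_i/K_j\xrightarrow{\ \sim\ }\varpi^iL/\varpi^jL .
\end{equation}
If $t_*\varphi$ is supported in $\varpi^iL$ and invariant under $\varpi^jL$ for such $i$ and $j$, we let $\varphi_t$ be the corresponding $K_j$-invariant measure on $K_i$. For $\varphi$ of level $m$ this defines $\varphi_t$ whenever $\val t\geq 3m$. For any analytic chart $\varepsilon$ with $\varepsilon(0)=1$ and $d\varepsilon_0=\mathrm{id}$ we have $\varphi_t=\varepsilon_*t_*\varphi$ for small $t$ (Lemma \ref{lem:chart}).

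\subsection{Main results}
In Theorems \ref{thm:exp}--\ref{thm:pt}, $\pi$ is an irreducible smooth complex representation of $G$, and $r\geq1$ is an integer with $\pi^{K_r}\neq0$. By additivity, the expansions extend to representations of finite length.

\begin{introtheorem}[\S\ref{sec:exp}]\label{thm:exp}
There are a uniform constant $c_{exp}$ and unique distributions $D_{\pi,0},\dots,D_{\pi,\nu}$ on $\fg^*$ such that for any
\begin{itemize}
\item $m\geq1$ and $\varphi\in\cH(\fg)$ of level $m$,
\item $t\in F^\times$ with $\val t\geq c_{exp}(r+m)$,
\end{itemize}
we have
$$\chi_\pi(\varphi_{t^2})=\sum_{d=0}^{\nu}|t|^{-2d}\,D_{\pi,d}(\widehat\varphi).$$
These distributions have the following properties.
\begin{enumerate}
\item $D_{\pi,d}$ is $G$-invariant and supported in $\cN$.
\item $D_{\pi,d}(f(t^2\,\cdot))=|t|^{-2d}D_{\pi,d}(f)$ for all $f\in C_c^\infty(\fg^*)$ and $t\in F^\times$.
\item $D_{\pi,d}=0$ unless $2d$ is the dimension of a nilpotent orbit in the complex semisimple Lie algebra with the absolute root system of $\bfG$.
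\end{enumerate}
\end{introtheorem}

\begin{remark}
Suppose that $\cN$ consists of finitely many orbits $\fo$, each carrying a non-zero invariant measure $\mu_\fo$ that is locally finite on $\fg^*$. By induction on the orbits, the $\mu_\fo$ span the invariant distributions supported in $\cN$. So $\sum_dD_{\pi,d}=\sum_\fo c_\fo(\pi)\mu_\fo$, and the expansion takes its familiar shape. In characteristic zero the $c_\fo(\pi)$ are Harish-Chandra's coefficients.
\end{remark}

\begin{introtheorem}[\S\ref{sec:growth}]\label{thm:growth}
Let $d(\pi)$ be the largest $d$ with $D_{\pi,d}\neq0$. There are a uniform constant $c_{gr}$ and polynomials $P_0,P_1\in\Q[y]$, both of degree $d(\pi)$, such that
$$\dim\pi^{K_n}=P_{\,n\bmod 2}(q^n)\qquad\text{for all }n\geq c_{gr}\,r .$$
For large $n$, a formula of the same kind, with the same degree, holds for the congruence subgroups of any smooth $\cO$-model of $\bfG$. Moreover, $D_{\pi,d(\pi)}$ is a positive measure.
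\end{introtheorem}

For $X\in L$, let $c(X)\in\Z_{\geq0}\cup\{\infty\}$ be the least $c$ such that $[L,X]+(L\cap\fp')\supset\varpi^cL$ for the Lie algebra $\fp'$ of every minimal parabolic $F$-subgroup. It is finite if $X$ is regular semisimple (Lemma \ref{lem:rss}). Let $\widehat D_{\pi,d}$ be the generalized function $\varphi\mapsto D_{\pi,d}(\widehat\varphi)$ on $\fg$.

\begin{introtheorem}[\S\ref{sec:pt}]\label{thm:pt}
There is a uniform constant $c_{pt}$ with the following property. Let $X\in L$ with $c:=c(X)<\infty$. Then each $\widehat D_{\pi,d}$ is constant on $X+\varpi^{2c+1}L$. If $\val t\geq c_{pt}(r+c)$, then on the coset of all $\gamma\in K_{2\val t}$ with $\log\gamma\in t^2(X+\varpi^{2c+1}L)$ the character is constant, and
$$\chi_\pi(\gamma)=\sum_{d=0}^\nu|t|^{-2d}\,\widehat D_{\pi,d}(X).$$
\end{introtheorem}

\begin{introtheorem}[\S\ref{sec:formula}]\label{thm:fin}
There is a uniform constant $c_{fin}$ with the following property. Let $r\geq 1$ and $l:=r+c_{fin}$. Let $\pi_1,\dots,\pi_k$ be irreducible representations with $\pi_i^{K_r}\neq0$, and let $b_i\in\C$ satisfy $\sum_ib_i\tr(\,\cdot\,|\pi_i^{K_l})=0$ on $K$. Then $\sum_i b_i\chi_{\pi_i}$ vanishes on $K_l$, and so $\sum_ib_iD_{\pi_i,d}=0$ for all $d$.
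\end{introtheorem}

Thus for given $r$ and $d$, the distributions $D_{\pi,d}$ span a space whose dimension is at most the number of conjugacy classes of $K/K_l$.

\begin{remark}
Unlike the classical theorem, Theorem \ref{thm:exp} has a threshold that depends on the level of $\varphi$. This cannot be avoided in a statement that is independent of the chart, since two charts need not agree on $t_*\varphi$ when $\val t$ is small compared with that level. We do not claim that the $D_{\pi,d}$ determine the germ of $\chi_\pi$, or that they are measures for $d<d(\pi)$.
\end{remark}

\subsection{Related results}
In characteristic zero the expansion is due to Howe \cite{Howe} for $\mathrm{GL}_n$ and to Harish-Chandra \cite{HC99} in general. For large residual characteristic, Waldspurger \cite{Wal} and DeBacker \cite{DeB} found a range of validity that is much sharper than ours. The formulation through contracted test functions is modeled on the asymptotic expansion of Barbasch and Vogan \cite{BV} for real groups.

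In positive characteristic, characters near singular points were studied by Rodier \cite{Rod} for $\mathrm{GL}_n$ and by Lemaire \cite{Lem04,Lem05} for $\mathrm{GL}_n(D)$ and $\mathrm{SL}_n(D)$. General groups are treated in \cite{DeB,CGH,Tsa}, under hypotheses that exclude small characteristics. To our knowledge, no expansion was known for general groups in small characteristic.

Meyer and Solleveld \cite{MS12} bounded $\dim\pi^{K_n}$ from above in every characteristic. They used the resolutions of \cite{SS,MS10} over large balls in the building, and our \S\ref{sec:formula} starts from their method. Polynomial growth in arbitrary characteristic was proved by Henniart and Vign\'eras for $\mathrm{GL}_n(D)$ and $\mathrm{SL}_2$ \cite{HV1,HV2}. Theorem \ref{thm:growth} gives it for all groups, for complex representations. Theorem \ref{thm:fin} is related to Howe's conjecture for the group, which Barbasch and Moy \cite{BM} proved using the building.

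Our starting point was the paper \cite{AGKS} of Aizenbud, Gourevitch, Kazhdan and Sayag. They prove that several classical results hold in any characteristic with bounds that are linear in the level. Among these are a recurrence for matrix coefficients and the local constancy of characters. Their constants depend on $\pi$. We prove a recurrence for the character instead, and it is essential for us that the constant depends neither on $\pi$ nor on $F$.

\subsection{Ideas of the proofs}
It is natural to try to import the expansion from characteristic zero by Kazhdan's method of close local fields \cite{Kaz}. Done directly, this fails. A field $F'$ of characteristic zero with ramification index $e$ resembles $F$ only up to depth $e$, while Harish-Chandra's theorem for $F'$ applies only beyond a depth that grows with $e$. There is no range in which both are known to apply.

We bridge this gap by a rigidity statement. The resolution of $\pi$ over the building expresses $\chi_\pi(\varphi_{\varpi^n})$ as a sum over the facets of a Weyl cone. Up to a power of $q$, the summand at a cocharacter $\lambda$ depends only on the integers $n-\langle\alpha,\lambda\rangle$, truncated to a fixed window. So the sum is a combination of geometric series over polytopes, and it is an exponential polynomial in $n$ as soon as $n\geq c(r+m)$. The constant $c$ comes from the root system alone.

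Over $F'$, Harish-Chandra's theorem identifies this exponential polynomial for very large $n$. An exponential polynomial is determined by its tail, so the expansion over $F'$ already holds for $n\geq c(r+m)$, however ramified $F'$ is. In this range it can be transferred to $F$.

For Theorem \ref{thm:pt} we combine the same formula with Harish-Chandra's submersion principle \cite{HC80}. We use the principle quantitatively, as in \cite{AGKS}, but at the scale of $K_n$.

\subsection{Structure of the paper}
In \S\ref{sec:prelim} we fix the data attached to $\bfG$. In \S\ref{sec:formula} we derive the formula for the character and prove Theorem \ref{thm:fin}. In \S\ref{sec:rec} we prove the rigidity statement. Theorems \ref{thm:exp}, \ref{thm:growth} and \ref{thm:pt} are proved in \S\ref{sec:exp}, \S\ref{sec:growth} and \S\ref{sec:pt}. Appendix \ref{sec:app} contains the proofs of the supporting lemmas.

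\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
\begin{enumerate}
\item Representations are smooth and complex. Irreducible ones are admissible.
\item Integrals over compact groups use the Haar probability measure.
\item An \emph{exponential polynomial} is a linear combination of functions $n\mapsto n^ky^n$ on $\Z$, with $k\geq0$ and $y\in\C^\times$. Two exponential polynomials that agree for all large $n$ are equal.
\item Only finitely many relative root systems occur for a given absolute rank. So a constant that depends only on the relative root system can be taken uniform.
\end{enumerate}

\subsection{Notation and choices of the data}
Our reference for Bruhat--Tits theory is \cite{KP}.

\begin{notation}\label{not:data}
$ $
\begin{enumerate}
\item $\cB$ is the reduced building of $G$. Facets are open polysimplices, and $G_\tau$ is the pointwise stabilizer of a facet $\tau$.
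\item $S$ is a maximal split torus whose apartment $\cA$ contains $x$, and $M$ is its centralizer. We take $x$ as the origin of $\cA$.
\item $\Phi\supset\Phi^+\supset\Delta$ are the roots of $S$, a positive system and its simple roots. The system $\Phi$ may be non-reduced.
\item $U$ and $U^-$ are the unipotent groups attached to $\Phi^+$ and $-\Phi^+$, and $P:=MU^-$. We write $\fg=\fp\oplus\fu$ for the corresponding decomposition and $\pr:\fg\to\fu$ for the projection.
\item $L_U:=L\cap\fu=\bigoplus_{\alpha\in\Phi^+}L_\alpha$ is the weight decomposition, and $d_\alpha$ is the rank of $L_\alpha$. Thus $\nu=\sum_{\alpha\in\Phi^+}d_\alpha$. By the Iwasawa decomposition, $\cN=\Ad^*(K)\fp^\perp$ is closed.
\item $G_{y,r}$ and $G_{y,r+}$ are the Moy--Prasad groups of \cite[Definition 13.2.1]{KP}, formed with the minimal congruent filtration of tori. Then $G_{x,n}=K_n$ for integers $n\geq1$, by \cite[Propositions 8.5.16 and 9.8.3]{KP}.
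\item Signs are chosen so that the root group $U_{\alpha,k}$ fixes $\{\alpha+k\geq0\}\subset\cA$, and $\lambda(\varpi)$ acts on $\cA$ as the translation by $-\lambda$. We put $\cC:=\{y\in\cA:\alpha(y)\leq0\text{ for all }\alpha\in\Delta\}$.
\item $N$ is the determinant of the Cartan matrix of $\Delta$. Since the coroots lie in $X_*(S)$, we can choose $\omega_\alpha\in X_*(S)$ with $\langle\beta,\omega_\alpha\rangle=N\delta_{\alpha\beta}$ for $\alpha,\beta\in\Delta$. For $u\in\Z_{\geq0}^\Delta$ put
$$\lambda_u:=\sum_{\alpha\in\Delta}u_\alpha\omega_\alpha,\qquad a_u:=\lambda_u(\varpi).$$
\item $\Omega:=\{y\in\cA:-N<\alpha(y)\leq0\text{ for all }\alpha\in\Delta\}$. Let $c_0$ be a uniform integer with $|\alpha|\leq c_0$ on $\overline\Omega$ for all $\alpha\in\Phi$.
\end{enumerate}
\end{notation}

The set of affine roots is stable under adding integers, and $x$ is special. So $\Omega$ is a union of a finite set $\cF$ of facets, and every facet in $\cC$ is uniquely of the form $a_u\sigma$ with $\sigma\in\cF$ and $u\in\Z_{\geq0}^\Delta$.

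\subsection{Basic facts on the data}\label{ssec:facts}
We use the following standard facts.
\begin{itemize}
\item An element of $K$ that stabilizes a facet fixes it pointwise. Every $K$-orbit of facets contains exactly one facet of $\cC$.
\item The group $P\cap K$ fixes $\cC$ pointwise. For a facet $\tau\subset\cC$ we have $U\cap G_\tau\subset K$, and $K\cap G_\tau$ is generated by $P\cap K$ and $U\cap G_\tau$.
\item The groups $P$ and $U$ extend to closed smooth subgroup schemes $\mathcal P,\cU\subset\cG$, and the product map $\mathcal P\times\cU\to\cG$ is an open immersion. Hence $K_n=(P\cap K_n)(U\cap K_n)$ for $n\geq1$, and the Haar measure of $K_n$ is the product measure.
\end{itemize}

Formal coordinates on $\cG$ along the identity section, tangent to the identity of $L$, identify $K_1$ with $\varpi L$. In these coordinates the group law is given by power series over $\cO$, the cosets of $K_j$ are the cosets of $\varpi^jL$, and \eqref{eq:log} is the identity map. In particular, $\varphi_t$ is $t_*\varphi$ read in these coordinates, and does not depend on the choice of $i$ and $j$.

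\begin{lemma}[\S\ref{app:chart}]\label{lem:chart}
Let $\varepsilon$ be an analytic map from a neighborhood of $0$ in $\fg$ to $G$, with $\varepsilon(0)=1$ and $d\varepsilon_0=\mathrm{id}$. For every $\varphi\in\cH(\fg)$ we have $\varphi_t=\varepsilon_*t_*\varphi$ for all small $t$.
\end{lemma}

\begin{lemma}[\S\ref{app:chart}]\label{lem:e}
There is an isomorphism of $\cO$-schemes $e$ from the affine space $L_U$ to $\cU$ that is $S$-equivariant, sends $0$ to $1$, and has differential equal to the identity at $0$.
\end{lemma}

We fix such an $e$, and also write $e:\fu\to U$ for its generic fiber. For $\gamma\in K_1$ we define $Y(\gamma)\in\varpi L_U$ by
$$\gamma\in(P\cap K_1)\,e(Y(\gamma)).$$

\begin{lemma}[\S\ref{app:cons}]\label{lem:cons}
Let $r\geq1$ be an integer. For a vertex $y$ of $\cB$ put $H_y:=G_{y,r+}$.
\begin{enumerate}
\item If $y$ and $y'$ are vertices of one facet, then $H_{y'}$ normalizes $H_y$.
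\item If a vertex $z$ lies in every apartment that contains $y$ and $y'$, then $H_z\subset H_yH_{y'}$.
\item If $y\in\overline\Omega$, then $K_{r+c_0+1}\subset H_y$. If moreover $r\geq c_0$, then $H_y\subset K$.
\end{enumerate}
\end{lemma}

\section{A formula for the character near the identity -- the proof of Theorem \ref{thm:fin}}\label{sec:formula}

In this section and the next, $(\pi,V)$ is irreducible with $V^{K_r}\neq0$, and
$$s:=r+c_0+1 .$$
For a facet $\tau$ let $V_\tau$ be the space of vectors fixed by $H_y$ for all vertices $y$ of $\tau$.

\begin{theorem}[{\cite[Theorem 2.4]{MS10}}]\label{thm:MS}
Let $(p_y)$ be a $G$-equivariant family of idempotent operators on $V$, indexed by the vertices of $\cB$. Assume that $p_y$ and $p_{y'}$ commute when $y$ and $y'$ are adjacent. Assume also that $p_yp_zp_{y'}=p_yp_{y'}$ when $z$ is adjacent to $y$ and lies in every apartment containing $y$ and $y'$.

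Then for every convex subcomplex $\Sigma\subset\cB$, the cellular chain complex of $\Sigma$ with coefficients $\tau\mapsto\bigcap_{y\in\overline\tau}p_yV$ is a resolution of $\sum_{y\in\Sigma}p_yV$.
\end{theorem}

By Lemma \ref{lem:cons}, the theorem applies to the operators of averaging over the groups $H_y$.

\begin{notation}
$ $
\begin{enumerate}
\item For $R\geq1$, let $\Sigma_R$ be the set of points of $\cB$ fixed by $K_R$. It is a $K$-stable convex subcomplex. Put $V_R:=\sum_{y\in\Sigma_R}V^{H_y}$, where $y$ runs over vertices.
\item For $\sigma\in\cF$ put $E_\sigma:=\{Y\in\fu:e(Y)\in G_\sigma\}$. Define $\Psi_\sigma:\fu\to\C$ by
$$\Psi_\sigma(Y):=\begin{cases}\tr(e(Y)\,|\,V_\sigma)&\text{if }Y\in E_\sigma,\\0&\text{otherwise.}\end{cases}$$
\end{enumerate}
\end{notation}

By Lemma \ref{lem:cons}(3), $K_s$ fixes $\sigma$ and acts trivially on $V_\sigma$. Also $U\cap G_\sigma\subset K$. Therefore
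\begin{equation}\label{eq:Psi}
E_\sigma\subset L_U,\text{ and both }E_\sigma\text{ and }\Psi_\sigma\text{ are invariant under translation by }\varpi^sL_U .
\end{equation}

\begin{lemma}\label{lem:state}
Let $\sigma\in\cF$ and $u\in\Z_{\geq0}^\Delta$.
\begin{enumerate}
\item If $a_u\sigma\subset\Sigma_R$, then $R\geq\langle\alpha,\lambda_u\rangle$ for all $\alpha\in\Phi^+$. Under these inequalities, whether $a_u\sigma\subset\Sigma_R$ depends only on $\sigma$ and on the numbers $\min(R-\langle\alpha,\lambda_u\rangle,s)$.
\item We have
$$[K:K\cap G_{a_u\sigma}]=b\cdot\prod_{\alpha\in\Phi^+}q^{d_\alpha\langle\alpha,\lambda_u\rangle},$$
where $b$ depends only on $\sigma$ and on the set $I(u):=\{\alpha\in\Delta:u_\alpha=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $K_R=(P\cap K_R)\,e(\varpi^RL_U)$, and the first factor fixes $\cC$. So $K_R$ fixes $a_u\sigma$ if and only if
$$\bigoplus_{\alpha\in\Phi^+}\varpi^{R-\langle\alpha,\lambda_u\rangle}L_\alpha\subset E_\sigma .$$
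Now apply \eqref{eq:Psi}.

(2) Put $H:=K\cap G_{a_u\sigma}$, and write $[K:H]=[K:K_1H]\,[K_1:K_1\cap H]$. The set of positive roots with $\langle\alpha,\lambda_u\rangle=0$ is determined by $I(u)$.

The group $H$ is generated by $P\cap K$ and $e(\Ad(a_u)E_\sigma)$. The image of $\Ad(a_u)E_\sigma$ in $L_U/\varpi L_U$ depends only on $\sigma$ and $I(u)$. Hence so does $[K:K_1H]$.

The number $[K_1:K_1\cap H]^{-1}$ is the relative volume, in $\varpi L_U$, of the set
$$\varpi L_U\cap\Ad(a_u)E_\sigma=\Ad(a_u)\{Y\in E_\sigma:Y_\alpha\in\varpi L_\alpha\text{ whenever }\langle\alpha,\lambda_u\rangle=0\}.$$
The set in braces depends only on $\sigma$ and $I(u)$, and $\Ad(a_u)$ multiplies volumes by $\prod_\alpha q^{-d_\alpha\langle\alpha,\lambda_u\rangle}$.
\end{proof}

In particular $\Sigma_R$ is finite, so $V_R$ is a finite-dimensional representation of $K$. Let $\theta_R$ be its character.

\begin{prop}\label{prop:formula}
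$ $
\begin{enumerate}
\item For every locally constant measure $f$ on $K$, we have $\chi_\pi(f)=\int\theta_R\,f$ for all large $R$.
\item For $\gamma\in K_s$,
$$\theta_R(\gamma)=\sum_{\substack{\sigma\in\cF,\ u\in\Z_{\geq0}^\Delta\\ a_u\sigma\subset\Sigma_R}}(-1)^{\dim\sigma}\,[K:K\cap G_{a_u\sigma}]\int_K\Psi_\sigma\bigl(\Ad(a_u^{-1})\,Y(k\gamma k^{-1})\bigr)\,dk .$$
\end{enumerate}
\end{prop}

\begin{proof}
(1) The sum of all the spaces $V^{H_y}$ is a subrepresentation containing $V^{K_r}$, so it equals $V$. The complexes $\Sigma_R$ exhaust $\cB$. Hence the finite-dimensional image of $\pi(f)$ lies in $V_R$ for large $R$.

(2) For a facet $\tau$ and $\gamma\in K$, put $\chi_\tau(\gamma):=\tr(\gamma|V_\tau)$ if $\gamma$ fixes $\tau$, and $\chi_\tau(\gamma):=0$ otherwise. By Theorem \ref{thm:MS} and \S\ref{ssec:facts},
$$\theta_R(\gamma)=\sum_{\tau\subset\Sigma_R}(-1)^{\dim\tau}\chi_\tau(\gamma)=\sum_{\tau\subset\Sigma_R\cap\cC}(-1)^{\dim\tau}[K:K\cap G_\tau]\int_K\chi_\tau(k\gamma k^{-1})\,dk .$$
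Let $\tau=a_u\sigma$, and write $\gamma\in K_s$ as $p\,e(Y(\gamma))$ with $p\in P\cap K_s$. Then
$$a_u^{-1}\gamma a_u=(a_u^{-1}pa_u)\,e\bigl(\Ad(a_u^{-1})Y(\gamma)\bigr).$$
Since $\lambda_u$ is dominant, $a_u^{-1}pa_u$ lies in $K_s$. So it fixes $\sigma$ and acts trivially on $V_\sigma$. Therefore $\chi_\tau(\gamma)=\Psi_\sigma(\Ad(a_u^{-1})Y(\gamma))$. As $K_s$ is normal in $K$, this also applies to $k\gamma k^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fin}]
Put $c_{fin}:=2c_0+1$. Apply this section with $r+c_0$ in place of $r$, so that $s=l$. For $\sigma\in\cF$, let $H$ be the group generated by the $H_y$ for the vertices $y$ of $\sigma$. By Lemma \ref{lem:cons}(3), $K_l\subset H\subset K$. Thus for $Y\in E_\sigma$,
$$\Psi_\sigma(Y)=\int_H\tr\bigl(e(Y)h\,|\,V^{K_l}\bigr)\,dh .$$
So $\Psi_\sigma$ is a linear function of the character of $K$ on $V^{K_l}$. By Proposition \ref{prop:formula}, $\sum_i b_i\chi_{\pi_i}$ vanishes on $K_l$. The statement about the $D_{\pi_i,d}$ then follows from Theorem \ref{thm:exp}, whose proof does not use the present theorem.
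\end{proof}

\section{Effective recurrence for the character}\label{sec:rec}

\begin{prop}\label{prop:rec}
There is a uniform integer $c_{rec}\geq1$ with the following property. Let $m\geq1$, and let $\varphi\in\cH(\fg)$ be supported in $L$ and invariant under $\varpi^mL$. Put $T(n):=\chi_\pi(\varphi_{\varpi^n})$ for $n\geq m$. Then:
\begin{enumerate}
\item $T(n)$ agrees with an exponential polynomial for $n\geq c_{rec}(r+m)$.
\item $T(n)=O(n^{|\Delta|}q^{\nu n})$.
\item If $\widehat\varphi$ vanishes on $\cN$, then $T(n)=0$ for $n\geq m+s$.
\end{enumerate}
\end{prop}

\begin{proof}[Idea of the proof]
We cut the sum of Proposition \ref{prop:formula} into polytopes on which the summand is a geometric progression. The shapes of the polytopes depend only on $\Phi$. The parameters $r$ and $m$ only move their faces, by a distance $O(r+m)$. We then apply a lemma on sums over polytopes twice: first to bound the radius $R$, and then to the variable $n$.
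\end{proof}

The lemma is a standard consequence of the rationality of generating functions of cones. We include the proof because we need the threshold.

\begin{lemma}\label{lem:poly}
Let $\Pi$ be the set of points $(u,n,w)\in\Z_{\geq0}^k\times\Z_{\geq0}\times\Z^{k'}$ that satisfy a given finite system of homogeneous linear inequalities with integer coefficients. Assume that each fiber $\Pi_{n,w}:=\{u:(u,n,w)\in\Pi\}$ is finite. Then there is $C$, depending only on $\Pi$, such that for any $w$, any integral linear form $\ell$ and any $q>0$, the function
$$n\mapsto\sum_{u\in\Pi_{n,w}}q^{\ell(u,n,w)}$$
agrees with an exponential polynomial for $n>C(1+|w|)$. Here $|w|:=\sum_i|w_i|$.
\end{lemma}

\begin{proof}
Cut the cone defined by the inequalities along the coordinate hyperplanes, and triangulate. This writes $\Pi$ as a finite disjoint union of sets $v+\Z_{\geq0}g_1+\dots+\Z_{\geq0}g_p$, where the $g_i$ are linearly independent integer vectors that lie in one closed orthant together with $v$. It suffices to treat one such set.

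The function $|w|$ is additive on the orthant. So in a point with given $w$, the generators with $w(g_i)\neq0$ occur at most $|w|$ times in total. A generator with $w(g_i)=0$ has $n(g_i)>0$, since the fibers are finite. Hence the generating series $\sum q^{\ell(u,n,w)}z^n$, for fixed $w$, equals
$$A(z)\prod_{w(g_i)=0}\bigl(1-q^{\ell(g_i)}z^{n(g_i)}\bigr)^{-1},$$
where $A$ is a polynomial of degree at most $n(v)+|w|\max_in(g_i)$. By partial fractions, the coefficient of $z^n$ is an exponential polynomial for $n>\deg A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rec}]
Since \eqref{eq:log} is $K$-equivariant, we may replace $\varphi$ by its average under $\Ad(K)$. This preserves all the hypotheses, including that of (3). For $n\geq m+s$ and $R\geq1$ put
$$T(n,R):=\int\theta_R\,\varphi_{\varpi^n}.$$

\emph{Step 1. The summands.}
Let $\varphi^U:=\pr_*\varphi$. It is a $\varpi^mL_U$-invariant measure on $L_U$. For $\gamma\in K_n$ we have $Y(\gamma)\equiv\pr(\log\gamma)$ modulo $\varpi^{n+m}L_U$, and $Y$ sends the uniform measure on a coset of $K_{n+m}$ to the uniform measure on a coset of $\varpi^{n+m}L_U$. So the push-forward of $\varphi_{\varpi^n}$ under $\varpi^{-n}Y$ is $\varphi^U$. For $j\in\Z^{\Phi^+}$ put
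$$J_\sigma(j):=\int_{L_U}\Psi_\sigma\Bigl(\sum_{\alpha\in\Phi^+}\varpi^{j_\alpha}Z_\alpha\Bigr)\,\varphi^U(Z).$$
Proposition \ref{prop:formula}(2) gives
\begin{equation}\label{eq:TnR}
T(n,R)=\sum_{a_u\sigma\subset\Sigma_R}(-1)^{\dim\sigma}\,[K:K\cap G_{a_u\sigma}]\;J_\sigma\bigl((n-\langle\alpha,\lambda_u\rangle)_{\alpha\in\Phi^+}\bigr).
\end{equation}
The Fourier transform of $\varphi^U$ is the restriction of $\widehat\varphi$ to $\fp^\perp\subset\cN$. If this restriction vanishes, then all the $J_\sigma$ vanish. This proves (3).

By \eqref{eq:Psi}, $J_\sigma(j)$ does not depend on $j_\alpha$ in the range $j_\alpha\geq s$. In the range $j_\alpha\leq-m$, the integrand vanishes unless $Z_\alpha\in\varpi^{-j_\alpha}L_\alpha\subset\varpi^mL_\alpha$, and there the density of $\varphi^U$ does not depend on $Z_\alpha$. Substituting $Z_\alpha=\varpi^{-j_\alpha}W$, we see that $q^{-d_\alpha j_\alpha}J_\sigma(j)$ does not depend on $j_\alpha$ in this range.

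\emph{Step 2. Decomposition into polytopes.}
Split the sum \eqref{eq:TnR} according to $\sigma$ and to the following alternatives:
\begin{itemize}
\item for each $\alpha\in\Delta$, either $u_\alpha=0$ or $u_\alpha\geq1$;
\item for each $\alpha\in\Phi^+$, the integer $n-\langle\alpha,\lambda_u\rangle$ is at most $-m$, or equals a given integer in $(-m,s)$, or is at least $s$;
\item for each $\alpha\in\Phi^+$, the integer $R-\langle\alpha,\lambda_u\rangle$ equals a given integer in $[0,s)$, or is at least $s$.
\end{itemize}
For a given choice, let $\Phi'$ be the set of roots with $n-\langle\alpha,\lambda_u\rangle\leq-m$. By Lemma \ref{lem:state} and Step 1, the corresponding part of \eqref{eq:TnR} is a constant, independent of $n$ and $R$, times
\begin{equation}\label{eq:piece}
\sum_uq^{\ell(u,n)},\qquad\ell(u,n):=\sum_{\alpha\in\Phi'}d_\alpha n+\sum_{\alpha\in\Phi^+\smallsetminus\Phi'}d_\alpha\langle\alpha,\lambda_u\rangle .
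\end{equation}
Here $u$ runs over the solutions of the chosen conditions.

Collect the numbers $1$, $m$, $s$ and the given integers into a vector $w$. Then $|w|\leq(2|\Phi^+|+2)(m+s)$, and the conditions become a homogeneous system of inequalities in $(u,n,R,w)$. This system belongs to a finite list that depends only on $\Phi$. It has finitely many solutions $u$ for given $(n,R,w)$, because of the conditions on $R$.

\emph{Step 3. Bounding the radius.}
Fix $n\geq m+s$. Apply Lemma \ref{lem:poly} to each sum \eqref{eq:piece}, with $R$ as the variable and $(n,w)$ as the parameter. We obtain a uniform integer $C_1$ such that $T(n,R)$ is an exponential polynomial in $R$ for $R\geq C_1n$. By Proposition \ref{prop:formula}(1), it equals $T(n)$ for large $R$. So this exponential polynomial is constant, and
$$T(n)=T(n,C_1n).$$

\emph{Step 4. Completion of the proof.}
Substitute $R=C_1n$ in the systems of Step 2. They still belong to a finite list that depends only on $\Phi$. Lemma \ref{lem:poly}, with $n$ as the variable, gives a uniform $C_2$ such that $T(n)$ is an exponential polynomial for $n\geq C_2(m+s)$. Since $s\leq(c_0+2)r$, this proves (1).

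Finally, $\langle\alpha,\lambda_u\rangle<n+m$ for $\alpha\notin\Phi'$, so $\ell(u,n)\leq\nu(n+m)$. Each sum \eqref{eq:piece} has $O(n^{|\Delta|})$ terms. This proves (2).
\end{proof}

\section{The expansion -- the proof of Theorem \ref{thm:exp}}\label{sec:exp}

We need two published results.

\begin{theorem}[{Harish-Chandra, \cite[Theorem 16.2 and \S3]{HC99}}]\label{thm:HC}
Assume that $F$ has characteristic zero. Then $\cN$ consists of finitely many orbits $\fo$, and their invariant measures $\mu_\fo$ are distributions on $\fg^*$ that satisfy $\mu_\fo(f(t^2\,\cdot))=|t|^{-\dim\fo}\mu_\fo(f)$. For every irreducible $\pi$ there are numbers $c_\fo(\pi)$ such that
$$\chi_\pi(\exp_*\varphi)=\sum_\fo c_\fo(\pi)\,\mu_\fo(\widehat\varphi)$$
for all $\varphi\in\cH(\fg)$ supported in a small enough neighborhood of $0$.
\end{theorem}

\begin{theorem}[Kazhdan \cite{Kaz} for split groups, Ganapathy \cite{Gan19,Gan22} in general]\label{thm:close}
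Assume that $F$ has positive characteristic, and let $l\geq1$. There exist
\begin{itemize}
\item a local field $F'$ of characteristic zero and an isomorphism $\cO/\varpi^l\cong\cO'/\varpi'^l$,
\item a connected reductive $F'$-group $\bfG'$ with the same absolute root datum as $\bfG$, and a special vertex of its building, with parahoric group scheme $\cG'$,
\item an isomorphism of group schemes $\cG\otimes\cO/\varpi^l\cong\cG'\otimes\cO'/\varpi'^l$,
\end{itemize}
such that the resulting isomorphism $\C[K/K_l]\cong\C[K'/K'_l]$ extends to an isomorphism between the Hecke algebras of $(G,K_l)$ and $(G',K'_l)$.
\end{theorem}

Here $F'$ can be any field that is close enough to $F$. The isomorphism of group schemes is constructed in \cite{Gan19}, and that of Hecke algebras in \cite{Gan22}.

Let $\mathcal D$ be the finite set of integers $d$ such that $2d$ is the dimension of a nilpotent orbit in the complex semisimple Lie algebra with the absolute root system of $\bfG$.

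\begin{prop}\label{prop:exp}
Let $\pi$ be irreducible with $\pi^{K_r}\neq0$. Let $\varphi\in\cH(\fg)$ be supported in $L$ and invariant under $\varpi^mL$, where $m\geq1$. Then there are numbers $\delta_d$, for $d\in\mathcal D$, such that
$$\chi_\pi(\varphi_{t^2})=\sum_{d\in\mathcal D}\delta_d\,|t|^{-2d}\qquad\text{whenever }2\val t\geq c_{rec}(r+m).$$
\end{prop}

\begin{proof}
Let $k_0$ be the least integer with $2k_0\geq c_{rec}(r+m)$.

\emph{Case 1. $F$ has characteristic zero.}
Put $\delta_d:=\sum_{\dim\fo=2d}c_\fo(\pi)\mu_\fo(\widehat\varphi)$. The Fourier transform of $t^2_*\varphi$ is $\widehat\varphi(t^2\,\cdot)$. So by Lemma \ref{lem:chart} and Theorem \ref{thm:HC}, the required identity holds for all small $t$.

Fix $v\in\cO^\times$ and let $t=v\varpi^k$. Then $\varphi_{t^2}=(v^2_*\varphi)_{\varpi^{2k}}$. By Proposition \ref{prop:rec}(1), applied to $v^2_*\varphi$, the left-hand side is an exponential polynomial in $k$ for $k\geq k_0$. The right-hand side is also an exponential polynomial in $k$. They agree for large $k$, hence for all $k\geq k_0$.

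\emph{Case 2. $F$ has positive characteristic.}
Choose $l\geq\max(r,\,2(k_0+|\mathcal D|)+m)$ and data as in Theorem \ref{thm:close}. The simple module $\pi^{K_l}$ over the Hecke algebra corresponds to an irreducible representation $\pi'$ of $G'$, and $\pi'^{K'_l}\cong\pi^{K_l}$ compatibly with $K'/K'_l\cong K/K_l$. In particular $\pi'^{K'_r}\neq0$.

The isomorphism of group schemes identifies $L/\varpi^mL$ with $L'/\varpi'^mL'$. So it carries $\varphi$ to a measure $\varphi'$ on $L'$ that is invariant under $\varpi'^mL'$. It also respects the maps \eqref{eq:log} for $j\leq l$, since these are functorial in the group scheme over $\cO/\varpi^l$.

Let $\val t\geq k_0$ and $2\val t+m\leq l$, and let $t'\in\cO'$ correspond to $t$ modulo $\varpi^l$. Then $\varphi_{t^2}$ and $\varphi'_{t'^2}$ are corresponding elements of $\C[K/K_l]\cong\C[K'/K_l']$. The groups $\bfG$ and $\bfG'$ have the same constant $c_{rec}$ and the same set $\mathcal D$, and the fields have the same $q$. By Case 1 there are numbers $\delta_d^{(l)}$ such that, for all these $t$,
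$$\chi_\pi(\varphi_{t^2})=\chi_{\pi'}(\varphi'_{t'^2})=\sum_{d\in\mathcal D}\delta^{(l)}_d\,|t|^{-2d}.$$
By Vandermonde's determinant, the $\delta_d^{(l)}$ are determined by the values of the left-hand side at $t=\varpi^k$ for $k_0\leq k<k_0+|\mathcal D|$. So they do not depend on $l$. Every $t$ with $\val t\geq k_0$ is covered once $l$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Let $\varphi$ have level $m$, and put $\widetilde\varphi:=\varpi^{2m}_*\varphi$. This measure is supported in $L$ and invariant under $\varpi^{3m}L$, and $\varphi_{t^2}=\widetilde\varphi_{(t/\varpi^m)^2}$. Put $c_{exp}:=2c_{rec}+1$. If $\val t\geq c_{exp}(r+m)$, then $2(\val t-m)\geq c_{rec}(r+3m)$.

By Proposition \ref{prop:exp}, in this range $\chi_\pi(\varphi_{t^2})$ is a linear combination of the functions $|t|^{-2d}$, $d\in\mathcal D$. Define $D_{\pi,d}(\widehat\varphi)$ to be the coefficient of $|t|^{-2d}$. The coefficients are determined by the values at small $t$. So they are unique and linear in $\varphi$, and (3) holds.

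By Proposition \ref{prop:rec}(2), $D_{\pi,d}=0$ for $d>\nu$. Since $\cN$ is a cone, Proposition \ref{prop:rec}(3) shows that $D_{\pi,d}$ is supported in $\cN$.

Let $g\in G$ and let $\varepsilon$ be a chart as in Lemma \ref{lem:chart}. Then $X\mapsto g\,\varepsilon(\Ad(g^{-1})X)\,g^{-1}$ is another such chart. Hence $(\Ad(g)_*\varphi)_{t^2}$ is the conjugate of $\varphi_{t^2}$ by $g$ for small $t$. As $\chi_\pi$ is invariant, so is each $D_{\pi,d}$. This proves (1).

Finally, $(t^2_*\varphi)_{t_1^2}=\varphi_{(tt_1)^2}$ for small $t_1$. Comparing coefficients gives (2).
\end{proof}

\section{Growth of spaces of fixed vectors -- the proof of Theorem \ref{thm:growth}}\label{sec:growth}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
For $i\in\{0,1\}$ let $\varphi^i$ be the Haar probability measure on $\varpi^iL$. It has level $1$, and for $t=\varpi^k$ the measure $\varphi^i_{t^2}$ is the Haar probability measure on $K_{2k+i}$. By Theorem \ref{thm:exp}, there are polynomials $P_i$ such that
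$$\dim\pi^{K_{2k+i}}=P_i(q^{2k+i})\qquad\text{for }k\geq c_{exp}(r+1).$$
So we can take $c_{gr}:=4c_{exp}+1$. The polynomials take integer values at infinitely many integers, so their coefficients are rational. The sequence $\dim\pi^{K_n}$ is non-decreasing, so $P_0$ and $P_1$ have the same degree $d_0$, and their leading coefficients are positive. In particular $D_{\pi,d_0}\neq0$.

Let $\varphi$ have level $m$, and let $n:=2\val t$ be large. The abelian group $K_{n-m}/K_{n+m}$ acts on $\pi^{K_{n+m}}$. By \eqref{eq:log}, its characters have the form $\gamma\mapsto\psi(\xi(t^{-2}\log\gamma))$ with $\xi\in\fg^*$. On such a character, $\varphi_{t^2}$ acts by the scalar $\widehat\varphi(\xi)$. Therefore
$$|\chi_\pi(\varphi_{t^2})|\leq\sup|\widehat\varphi|\cdot\dim\pi^{K_{n+m}}=O(|t|^{-2d_0}),$$
and $\chi_\pi(\varphi_{t^2})\geq0$ if $\widehat\varphi\geq0$. The first fact gives $D_{\pi,d}=0$ for $d>d_0$, so $d_0=d(\pi)$. The second shows that $D_{\pi,d(\pi)}$ is positive, and hence is a measure.

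Now let $\cG_1$ be any smooth model of $\bfG$. Formal coordinates on $\cG_1$ give a chart that carries the Haar measure of $\varpi^n\Lie\cG_1$ to that of the $n$-th congruence subgroup. By Lemma \ref{lem:chart}, the first paragraph applies to these subgroups for large $n$. The $n$-th one lies between $K_{n+c}$ and $K_{n-c}$ for a fixed $c$, so the degree is again $d(\pi)$.
\end{proof}

\section{The pointwise expansion -- the proof of Theorem \ref{thm:pt}}\label{sec:pt}

Since $G=KP$, the number $c(X)$ is the least $c$ such that
\begin{equation}\label{eq:cX}
\pr[L,\Ad(k)X]\supset\varpi^cL_U\qquad\text{for all }k\in K .
\end{equation}

\begin{lemma}\label{lem:rss}
Suppose that $X\in L$ lies in the Lie algebra of a maximal torus $\mathbf T$, and that no root of $\mathbf T$ has differential vanishing at $X$. Then $c(X)<\infty$.
\end{lemma}

\begin{proof}
By Nakayama's lemma, the inclusion in \eqref{eq:cX} is an open condition on $k$ for each $c$. As $K$ is compact, it suffices to show that no non-zero $\xi\in\cN$ vanishes on $[\fg,X]$.

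Over an algebraic closure, $[\fg,X]$ is the sum of the root spaces of $\mathbf T$. So such a $\xi$ is fixed by $\mathbf T$. Its orbit under a Borel subgroup containing $\mathbf T$ is then the orbit of a unipotent group, and is closed. Since the flag variety is complete, the $\bfG$-orbit of $\xi$ is closed. But every element of $\cN$ is contracted to $0$ by a cocharacter. Hence $\xi=0$.
\end{proof}

\begin{lemma}[\S\ref{app:hensel}]\label{lem:hensel}
Let $\vartheta:\varpi\cO^a\to\cO^b$ be given by power series over $\cO$. Assume that its linear part $A$ satisfies $A(\cO^a)\supset\varpi^c\cO^b$. Then $\vartheta$ sends the uniform measure on $\varpi^{c+1}\cO^a$ to the uniform measure on $\vartheta(0)+\varpi^{c+1}A(\cO^a)$.
\end{lemma}

\begin{prop}\label{prop:const}
Let $X\in L$ with $c:=c(X)<\infty$, and let $n\geq\max(s,2c+1)$, where $s=r+c_0+1$. Then $\chi_\pi$ is constant on the coset
$$\Gamma_n(X):=\{\gamma\in K_n:\log\gamma\in\varpi^n(X+\varpi^{2c+1}L)\}.$$
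\end{prop}

\begin{proof}
By Proposition \ref{prop:formula}, it suffices to show that the push-forward of the Haar measure of $K$ under $k\mapsto\varpi^{-n}Y(k\gamma k^{-1})$ is the same for all $\gamma\in\Gamma_n(X)$. We check this on each coset $K_{c+1}k_0$. Replacing $\gamma$ by $k_0\gamma k_0^{-1}$ and $X$ by $\Ad(k_0)X$, we may assume that $k_0=1$.

In formal coordinates, $k$ is a point $\kappa\in\varpi^{c+1}L$, and $\gamma$ is a point $\varpi^nZ$ with $Z\in X+\varpi^{2c+1}L$. The function $Y(k\gamma k^{-1})$ is a power series over $\cO$ in $\kappa$ and $\varpi^nZ$. It vanishes at $Z=0$, and its part of degree one in $\varpi^nZ$ is $\pr(\Ad(k)\varpi^nZ)$.

Hence $\vartheta(\kappa):=\varpi^{-n}Y(k\gamma k^{-1})$ is a power series in $\kappa$ over $\cO$, congruent to $\pr(\Ad(k)Z)$ modulo $\varpi^n$. Modulo $\varpi^{2c+1}$, its constant term is $\pr X$ and its linear part is $\kappa\mapsto\pr[\kappa,X]$.

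By \eqref{eq:cX} and Nakayama's lemma, the image of the linear part of $\vartheta$ is the lattice $\Lambda:=\pr[L,X]\supset\varpi^cL_U$. By Lemma \ref{lem:hensel}, the push-forward is the uniform measure on
$$\vartheta(0)+\varpi^{c+1}\Lambda=\pr X+\varpi^{c+1}\Lambda .$$
This does not depend on $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pt}]
Put $c_{pt}:=3c_{exp}+c_0$, and let $\val t\geq c_{pt}(r+c)$. Write $t^2=v\varpi^n$ with $v\in\cO^\times$. The coset in the theorem is $\Gamma_n(vX)$, and $c(vX)=c$. By Proposition \ref{prop:const}, $\chi_\pi$ takes a constant value $h(t)$ on it.

Let $\varphi$ be the uniform probability measure on $X+\varpi^{2c+1}L$. It has level $2c+1$, and $\varphi_{t^2}$ is the uniform probability measure on $\Gamma_n(vX)$. By Theorem \ref{thm:exp},
$$h(t)=\chi_\pi(\varphi_{t^2})=\sum_{d}|t|^{-2d}D_{\pi,d}(\widehat\varphi).$$
If $\varphi_1\in\cH(\fg)$ is any measure supported in $X+\varpi^{2c+1}L$, then $\chi_\pi((\varphi_1)_{t^2})=h(t)\int\varphi_1$ for small $t$. Comparing coefficients gives $D_{\pi,d}(\widehat{\varphi_1})=D_{\pi,d}(\widehat\varphi)\int\varphi_1$. So $\widehat D_{\pi,d}$ is constant on $X+\varpi^{2c+1}L$, with value $D_{\pi,d}(\widehat\varphi)$.
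\end{proof}

\appendix
\section{Supporting statements}\label{sec:app}

\subsection{Coordinates}\label{app:chart}

\begin{proof}[Proof of Lemma \ref{lem:chart}]
In formal coordinates, $\varepsilon(X)=X+O(|X|^2)$. So there is a constant $c$ such that, for large $i$, the map $\varepsilon$ is an isometry of $\varpi^iL$ onto itself that is congruent to the identity modulo $\varpi^{2i-c}L$. It therefore preserves the Haar measure, and it preserves each coset of $\varpi^jL$ for $i\leq j\leq2i-c$. If $\varphi$ has level $m$, apply this with $i=\val t-m$ and $j=\val t+m$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:e}]
The ring $\cO[\cU]$ is graded by the characters of $S$. A strictly dominant cocharacter contracts $\cU$ to the identity section. So it defines a grading by non-negative integers, whose part of degree zero is $\cO$ and whose part of positive degree is the augmentation ideal $I$.

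By smoothness, $I/I^2$ is the dual of $L_U$, and its weight spaces are free. Choose an $S$-equivariant splitting of $I\to I/I^2$. The induced map $\operatorname{Sym}(I/I^2)\to\cO[\cU]$ is surjective, by induction on the degree. Its source is a domain and both rings have dimension $\nu+1$, so it is an isomorphism.
\end{proof}

\subsection{The groups $H_y$}\label{app:cons}

\begin{proof}[Proof of Lemma \ref{lem:cons}]
(1) The group $H_{y'}\subset G_{y',0+}$ fixes every facet whose closure contains $y'$. So it fixes $y$, and hence normalizes $H_y$.

(2) After conjugation we may assume that $y,y'\in\cA$, and then $z\in\cA$. For this proof, choose $\Phi^+$ so that $\alpha(y)\geq\alpha(y')$ for all $\alpha\in\Phi^+$. By \cite[Proposition 13.2.5]{KP},
$$H_z=(H_z\cap U)(H_z\cap M)(H_z\cap U^-).$$
The middle factor is the same for all points of $\cA$. The outer factors are generated by the affine root groups $U_\beta$ with $\beta(z)>r$, where $\beta$ has positive or negative gradient respectively.

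For such a $\beta$, the function $\beta-r$ is also an affine root. The half-apartment $\{\beta\leq r\}$ is an intersection of two apartments, and it does not contain $z$. So it does not contain both $y$ and $y'$. If the gradient of $\beta$ is positive, this gives $\beta(y)>r$, and so $U_\beta\subset H_y$. If it is negative, we get $U_\beta\subset H_{y'}$ in the same way. Thus $H_z\subset H_yH_{y'}$.

(3) For $y\in\overline\Omega$ and every affine root $\beta$ we have $|\beta(y)-\beta(x)|\leq c_0$. Both inclusions follow by comparing generators.
\end{proof}

\subsection{Push-forward of uniform measures}\label{app:hensel}

\begin{proof}[Proof of Lemma \ref{lem:hensel}]
After an integral change of basis in the source, $A(\kappa_1,\kappa_2)=A_0\kappa_1$, where $A_0$ is a square matrix and $\varpi^cA_0^{-1}$ is integral. Consider the map
$$(\kappa_1,\kappa_2)\mapsto\bigl(A_0^{-1}(\vartheta(\kappa)-\vartheta(0)),\,\kappa_2\bigr).$$
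On $\varpi^{c+1}\cO^a$ it differs from the identity by a map that vanishes at $0$ and has Lipschitz constant at most $q^{c}\cdot q^{-c-1}<1$. So it is an isometry of $\varpi^{c+1}\cO^a$ onto itself, and preserves the uniform measure. Composing it with $\kappa\mapsto\vartheta(0)+A\kappa$ gives $\vartheta$, and the lemma follows.
\end{proof}

\end{document}
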